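\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CH}{\mathcal H}
\newcommand{\CS}{\mathcal S}
\newcommand{\CV}{\mathcal V}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\hH}{\widehat{\mathcal H}}
\newcommand{\hS}{\widehat{\mathcal S}}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rb}{\overline{r}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
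\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\gal}{Gal}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\GSp}{\mathrm{GSp}}

\begin{document}

\title{Mazur's principle and Ihara's lemma\\ for Shimura varieties of Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a non-Eisenstein mod $l$ Hecke eigenspace in the cohomology of a Shimura variety of Hodge type, with Iwahori level at an unramified prime $p$. Suppose that Frobenius at $p$ has distinct eigenvalues, and that $l$ avoids an explicit finite set of primes. We show that the multiplicity space of the Galois representation is a sum of copies of one module for the Iwahori--Hecke algebra, which can be read off from the Satake parameter and the mod $l$ monodromy at $p$. This yields Mazur's principle, Ihara's lemma, and the exact set of parahoric levels, in any rank. It applies for instance to Siegel varieties, and to unitary groups at inert primes. When the cohomology lies in the middle degree, we also determine the monodromy types of all automorphic lifts.
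\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $\overline\rho$ be an irreducible mod $l$ Galois representation attached to a classical modular form, and let $p\neq l$ be a prime. Three theorems govern the presence of $p$ in the level. Mazur's principle (\cite{Ri2}, Theorem 6.1) removes a $\Gamma_0(p)$-structure when $\overline\rho$ is unramified at $p$ and $p\not\equiv1\pmod l$. Ihara's lemma says that the two degeneracy maps at $p$ stay jointly injective modulo $l$. Ribet's level raising theorem~\cite{Ri1}, which rests on Ihara's lemma, produces a form that is new at $p$ when the eigenvalues of Frobenius have ratio $p$. These results lead to the determination of all the levels of $\overline\rho$ in~\cite{Ri2} and~\cite{DT}.

Helm~\cite{He} proved a version of Mazur's principle for $U(2,1)$ Shimura varieties at split primes, assuming that the localized cohomology is torsion-free and lies in the middle degree. He asked three questions: what happens in higher rank, exactly which parahoric levels give rise to a given representation, and what happens when the group at $p$ is not $\GL_n$. Since then Boyer~\cite{Bo1,Bo2} has obtained versions for the Harris--Taylor varieties of any dimension, again at split primes. Fu~\cite{Fu} has treated $\GU(1,2)$ at inert primes, and van Hoften~\cite{vH} and Wang~\cite{Wa} have treated Siegel threefolds of paramodular level. Each of these arguments depends on the geometry of a particular special fiber. Here we answer all three questions for Shimura varieties of Hodge type at unramified primes, under the hypothesis on Frobenius that appears in Helm's first theorem. The same argument gives Ihara's lemma and level raising.

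To state the result, let $X_P$ be a Shimura variety of Hodge type with reflex field $E$, with parahoric level $P$ at an odd prime $p$, and with fixed level away from $p$. Assume that the group $G$ at $p$ is unramified, and that the Hodge cocharacter is nontrivial on each $\QQ_p$-simple factor of $G^{\rm ad}$. (Section~\ref{sec:basic} allows further direct factors.) Let $I\subset K$ be an Iwahori and a hyperspecial subgroup, let $\CH$ be the Iwahori--Hecke algebra, and put $H^j(P)=H^j_c((X_P)_{\overline E},\overline\FF_l)$. Let $V$ be the minuscule representation of the dual group attached to the Shimura datum.

Let $\mm$ be a system of eigenvalues on $H^*(I)$ for the Hecke operators away from $p$ and the center of $\CH$. We call $\mm$ \emph{non-Eisenstein} if all the Galois constituents of $H^*(I)_\mm$ are isomorphic to a single irreducible representation $\rb$ of dimension $\dim V$. In the Appendix we deduce this from the congruence relation when the Galois image is large.

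Two sets of roots of the dual group are attached to $\mm$. For split $G$, the set $\Sigma$ consists of the roots that take the value $p$ on the Satake parameter. These are the directions in which monodromy is possible. The subset $J_0\subset\Sigma$ consists of the directions in which $\rb$ has monodromy. The simple $\CH$-modules with the central character of $\mm$ are indexed by the subsets $J$ of $\Sigma$. There is a ``standard module'' $\Pi_{J_0}$ whose constituents are those with $J\supset J_0$, each occurring once. It plays the role of the modified local Langlands correspondence of~\cite{EH}.

\begin{theorem}\label{thm:intro}
Suppose that:
\begin{itemize}
\item $l$ exceeds the Coxeter numbers of the simple factors of $G$, and does not divide $p\,[K:I]$,
\item $\mm$ is non-Eisenstein, and
\item Frobenius at a place $v$ of $E$ above $p$ has distinct eigenvalues on $\rb$.
\end{itemize}
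Let $i$ be the least degree with $H^i(I)_\mm\neq0$. Then:
\begin{enumerate}
\item {\rm(Local-global compatibility)} The $\CH$-module $\Hom_{\gal(\overline E/E)}(\rb,H^i(I)[\mm])$ is a nonzero direct sum of copies of $\Pi_{J_0}$.
\item {\rm(Mazur's principle)} If $\rb$ is unramified at $v$, then it arises from level $K$. More generally, for a parahoric $P\supset I$ with $l\nmid[P:I]$, we have $H^*(P)_\mm\ne0$ if and only if $\Pi_{J_0}$ has a nonzero $P$-fixed vector.
\item {\rm(Ihara's lemma)} Every simple $\CH$-submodule of $H^i(I)_\mm$ is generic.
\item {\rm(Level raising)} If $\mm$ occurs only in the middle degree, and not in the boundary cohomology, then the monodromy types at $p$ of its automorphic lifts are exactly the sets $J$ with $J_0\subset J\subset\Sigma$.
\end{enumerate}
\end{theorem}

The first three parts need no vanishing theorem, and they apply to torsion classes. Nothing is assumed about the level at $l$ or about the restriction of $\rb$ to the places above $l$. Theorems~\ref{thm:main1}, \ref{thm:main2} and~\ref{thm:main3} give precise statements, under a weaker condition on Frobenius.

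Ihara's lemma in the form (3) was conjectured for definite unitary groups by Clozel, Harris and Taylor~\cite{CHT}. Yang~\cite{Ya} proved it for those groups, together with level raising, at split banal places where Frobenius is regular semisimple, under a genericity hypothesis and some further conditions. He remarks that his method extends to indefinite unitary groups, and raises the inert case as a problem. Other results for unitary groups are in~\cite{Bo3,LTX,Ta}. For unitary groups and $\GSp_4$ one can also change the level by automorphy lifting~\cite{BLGGT,BG,GG}. That method needs no condition on Frobenius, but it needs Taylor--Wiles hypotheses and conditions at $l$.

In place of the weight spectral sequence used in~\cite{He}, we use a formula of Yang and Zhu~\cite{YZ}, based on Zhu's unipotent categorical local Langlands correspondence~\cite{Zh}. It expresses $H^*(I)$ in terms of coherent sheaves on the stack of local parameters. What we need from these two preprints is stated in Theorem~\ref{thm:YZ}. Near a regular parameter the relevant stack has equations $u_ax_a=0$, one for each $a\in\Sigma$. Here $u_a$ is a function of Frobenius and $x_a$ is a component of the monodromy. For $\GL_n$ this local picture, and the use of maps between its components as Hecke operators, are found in~\cite{Hl} and~\cite{Ya}. We extend them to all unramified groups.

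Each equation gives a four-term exact sequence of sheaves. The main point of this paper is that on cohomology the two outer arrows are Hecke operators, and so commute with the \emph{global} Galois group, while the middle arrow is the monodromy between two eigenspaces of Frobenius. The sequence sees only these two eigenspaces, but the irreducibility of $\rb$ carries the information to all the others. This last step goes back to Mazur.

Several cases remain untreated. We say nothing about ramified groups or about irregular Satake parameters. In particular we do not reach the analogue of Ribet's theorem for $p\equiv1\pmod l$. Our conditions on $l$ also exclude some primes that are allowed in the earlier papers on particular groups.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Shimura varieties of Hodge type}\label{sec:basic}

Fix a Shimura datum $(\mathsf G,\mathsf X)$ of Hodge type and dimension $d>0$, with reflex field $E$ and Hodge cocharacter $\mu$. Fix an odd prime $p$ at which $\mathsf G$ is unramified, and a place $v$ of $E$ above $p$. The extension $E_v/\QQ_p$ is unramified; let $f$ be its degree.

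We assume that $\mathsf G_{\QQ_p}=G\times G'$, where $\mu$ is trivial on $G'$ and nontrivial on every $\QQ_p$-simple factor of $G^{\rm ad}$. If $\mathsf G^{\rm ad}(\mathbb R)$ has no compact factor, then $G'=1$ will do. For the varieties of~\cite{He}, the group $G'$ collects the places above $p$ other than the distinguished one. Let $I\subset K$ be an Iwahori and a hyperspecial subgroup of $G(\QQ_p)$. \emph{Throughout, $l$ is a prime that exceeds the Coxeter number of every simple factor of $\mathsf G^{\rm ad}$ and does not divide $p\,[K:I]$.} Put $k=\overline\FF_l$, and fix a square root of $p$ in $\overline\ZZ_l$.

Fix a neat level $U^p$ away from $p$, and a parahoric $P'\subset G'(\QQ_p)$ in which an Iwahori subgroup has index prime to $l$. For a parahoric $P\supset I$, let $X_P$ be the Shimura variety of level $U^pP'P$, and let $H^j(P)=H^j_c((X_P)_{\overline E},k)$. If $l\nmid[P:I]$, then $H^j(P)=e_PH^j(I)$, where $e_P$ is the idempotent attached to $P$. Let $\TT$ be the tensor product over $\overline\ZZ_l$ of the center of the Iwahori--Hecke algebra of $G$ with the spherical Hecke algebras at some set of primes, other than $p$ and $l$, at which $U^p$ is hyperspecial.

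Let $\hat G\supset\hat B=\hat T\hat U$ be the dual group of $G$, with its pinned Frobenius automorphism $\sigma$. Let $W$ be the group of $\sigma$-fixed elements of the Weyl group. Its elements have $\sigma$-fixed lifts to $\hat G$, and it acts simply transitively on the $\sigma$-stable Weyl chambers. Put
$$S=\hat T/(1-\sigma)\hat T,\qquad D=\hat T^\sigma .$$
Thus $S$ is a torus, and $S/W$ is the invariant-theoretic quotient of $\hat G\sigma$ by conjugation. The group scheme $D$ is diagonalizable, and its maximal subtorus $D^0$ maps isogenously onto $S$. The sum $2\rho^\vee$ of the positive coroots of $\hat G$ is a cocharacter of $D^0$.

Let $\Psi$ be the set of $\sigma$-orbits of roots of $\hat G$, and let $\Psi^+$ be the set of orbits of roots of $\hat B$. The members of an orbit $a$ have the same restriction to $D$, which we also call $a$. Let $\hg_a$ be the sum of their root spaces. For $t\in\hat T$, the operator $\Ad(t\sigma)$ permutes these root spaces cyclically, and its $|a|$th power is a scalar
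$$z_a(t)=\pm\prod_{\alpha\in a}\alpha(t).$$
We regard $z_a$ and $u_a=z_a-p^{|a|}$ as functions on $S$. For a point $\chi$ of $S$ over a field, put
$$\Sigma(\chi)=\{a\in\Psi: u_a(\chi)=0\}.$$
This is the set of $a$ for which $p$ is an eigenvalue of $\Ad(t\sigma)$ on $\hg_a$, where $t$ lifts $\chi$.

\begin{definition}
The point $\chi$ is \emph{very regular} if its stabilizer in $W$ is trivial, $z_a(\chi)\neq1$ for all $a\in\Psi$, and the elements of $\Sigma(\chi)$ are linearly independent in $X^*(D)\otimes\QQ$.
\end{definition}

Finally, let $r:\hat G\rtimes\sigma^{f\ZZ}\to\GL(V)$ be Langlands' minuscule representation attached to $\mu$. We absorb the half Tate twist by $d/2$ into the action of $\sigma^f$. The standard conventions differ by dualizing $V$ and by inverting Satake parameters. Our arguments are insensitive to these choices, and we make them so that Theorem~\ref{thm:YZ} reads as stated. Write $V=\bigoplus_\lambda V_\lambda$ for the decomposition into weight spaces for $D$.

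\begin{example}
For the Siegel variety of genus $g$, the representation $V$ is the spin representation. The conditions on $l$ are $l>2g$ and $l\nmid p\prod_{j=1}^g\frac{p^{2j}-1}{p-1}$.

For $\GU(n-1,1)$ with $n\geq3$, at an inert prime, $V$ has dimension $n$ and $f=2$. The conditions are $l>n$ and $l\nmid p\prod_{j=1}^n\frac{p^j-(-1)^j}{p-(-1)^j}$. Put $\alpha_j=t_j/t_{n+1-j}$, where $t_1,\dots,t_n$ are the diagonal entries of $t$. The elements of $\Sigma(\chi)$ record the relations $\alpha_j/\alpha_{j'}=p^2$ with $j\neq j'$ and $j+j'\neq n+1$, and the relations $\alpha_j=(-1)^np$ with $2j\neq n+1$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Iwahori--Hecke algebra}\label{sec:hecke}

In this section the coefficient field is $k$ or $\overline\QQ_l$, and the Shimura datum plays no role. We recall the Bernstein presentation of the Iwahori--Hecke algebra $\CH$ (see~\cite{Lu}). There is a subalgebra $\CA=\OO(S)$ with $\CH=\bigoplus_{w\in W}\CA T_w$, and the center is $\CZ=\CA^W$. For a simple reflection $s\in W$, with $(T_s+1)(T_s-q_s)=0$, put
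$$\gamma_s=\prod_{a>0,\ sa<0}\frac{p^{|a|}-z_a}{1-z_a},\qquad \tau_s=T_s+1-\gamma_s .$$
Then
\begin{equation}\label{eq:bernstein}
\gamma_s+{}^s\gamma_s=q_s+1,\qquad \tau_sh={}^sh\,\tau_s\ \ (h\in\CA),\qquad \tau_s^2=\gamma_s\,{}^s\gamma_s .
\end{equation}

Fix a very regular point $\chi$, and write $\Sigma=\Sigma(\chi)$. For $w\in W$ put
$$J(w)=\{a\in\Sigma: wa>0\}.$$
Every subset of $\Sigma$ is of this form, because linear independence provides a regular cocharacter of $D^0$ with any prescribed signs on $\Sigma$.

The map $S\to S/W$ is \'etale at $\chi$. So the completion $R$ of $\CZ$ at the image of $\chi$ is also the completed local ring of $S$ at $\chi$. The functions $z_a$ for $a\in\Sigma$ are, up to sign, independent characters of $S$. Hence the $u_a$ for $a\in\Sigma$ form a regular sequence in the maximal ideal $\mm_R$ of $R$. The other $u_a$ are units. We have $\CA\otimes_\CZ R=\prod_{w\in W}Re_w$, where the idempotent $e_w$ is supported at $w\chi$. Let $\hH=\CH\otimes_\CZ R$.

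We call a simple module \emph{generic} if it contains a nonzero vector on which every $T_s$ acts by $-1$. In characteristic zero the next lemma is essentially due to Rodier~\cite{Ro}.

\begin{lemma}\label{lem:hecke}
\begin{enumerate}
\item Each $e_{w'}\hH e_w$ is free of rank one over $R$. The ideal $e_w\hH e_{w'}\hH e_w$ of $e_w\hH e_w=R$ is generated by the product of the $u_a$ for $a$ in the symmetric difference $J(w)\,\triangle\,J(w')$.
\item The simple $\hH$-modules are indexed by the subsets $J$ of $\Sigma$. The module $L_J$ has $\dim e_wL_J=1$ if $J(w)=J$, and $e_wL_J=0$ otherwise.
\item We have $\hH e_K\cong\hH e_w$ when $J(w)=\emptyset$. Thus $L_\emptyset$ is the only simple module with a $K$-fixed vector. The only generic one is $L_\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $1-z_a$ are invertible at every $w\chi$, so $\tau_s\in\hH$. Define $\tau_w$ by choosing a reduced word for $w$. The $\tau_w$ are unitriangular with respect to the $T_w$, so they form a basis of $\hH$ over $\CA\otimes_\CZ R$. It follows that $e_{w'}\hH e_w=R\,\tau_{w'w^{-1}}e_w$.

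By~\eqref{eq:bernstein}, $\tau_s^2e_w$ is a unit times the product of the $u_a$ for $a\in J(w)\,\triangle\,J(sw)$. Along a minimal gallery each root changes sign at most once. Going from $w$ to $w'$ and back along such a gallery proves (1). Hence the projective modules $\hH e_w$ are indecomposable, and $\hH e_w\cong\hH e_{w'}$ exactly when $J(w)=J(w')$. This gives (2).

The projective module $\hH e_K\cong\CA\otimes_\CZ R$ has rank $|W|$ over $R$, so it is isomorphic to some $\hH e_w$. Thus exactly one $L_J$ has a $K$-fixed vector $y\neq0$. From $T_sy=q_sy$ we get $\tau_sy={}^s\gamma_s\,y$, that is,
$$\tau_se_{sw}y=\gamma_s(sw\chi)\,e_wy .$$
The scalar on the right is nonzero if $J(sw)\subset J(w)$. In that case $e_wy\ne0$ implies $e_{sw}y\neq0$. Along a minimal gallery ending at an element $w'$ with $J(w')=\emptyset$, the sets $J(w)$ decrease. So $e_{w'}y\neq0$, and $J=\emptyset$.

The same argument applies to the idempotent of the sign character, which exists because $[K:I]$ is invertible. There the relation is $\tau_sy=-\gamma_sy$, and one moves towards $J(w')=\Sigma$.
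\end{proof}

Let $J=J(w)$. The principal series $\hH e_w/\mm_R\hH e_w$ depends only on $J$, and each $e_{w'}$ cuts out a line in it. The lines with $J(w')\not\supset J$ span a submodule. Indeed, if $J(w')\not\supset J$ and $J(sw')\supset J$, then the wall between $w'$ and $sw'$ belongs to some $a\in J$ and separates $w'$ from $w$. So the line at $w'$ is $\tau_s$ times the line at $sw'$. It is killed by $\tau_s$, because $\tau_s^2$ is divisible by $u_a$ there.

\begin{definition}
The \emph{standard module} $\Pi_J$ is the quotient of $\hH e_w/\mm_R\hH e_w$ by this submodule. Its constituents are the $L_{J'}$ with $J'\supset J$, each occurring once.
\end{definition}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Galois representations}\label{sec:galois}

Let $\mm$ be a maximal ideal of $\TT$, with residue field $k$, such that $H^*(I)_\mm\neq0$. It determines a $W$-orbit in $S(k)$. Choose a point $\chi$ of this orbit, and write $\Sigma=\Sigma(\chi)$. Lift $\chi$ to $t_0\in D^0(k)$, and put $\Phi=r((t_0\sigma)^f)$. This operator preserves each $V_\lambda$, and its eigenvalues there do not depend on the lift.

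Choose a lift $\phi$ of arithmetic Frobenius to the Weil group of $\QQ_p$, and an element $\tau$ of inertia that generates tame inertia. Then $F=\phi^f$ is a Frobenius element at $v$.

\begin{definition}\label{def:main}
The ideal $\mm$ is \emph{non-Eisenstein} if all the Jordan--H\"older factors of $H^*(I)_\mm$ under $\gal(\overline E/E)$ are isomorphic to one representation $\rb$, of dimension $\dim V$. Such an $\mm$ is \emph{separated} if:
\begin{itemize}
\item every eigenvalue of $\Phi$ is an eigenvalue of $\rb(F)$, and
\item no eigenvalue of $\Phi$ occurs on two different spaces $V_\lambda$.
\end{itemize}
It is \emph{concentrated} if the maps $H^j(I)_\mm\to H^j((X_I)_{\overline E},k)_\mm$ are isomorphisms and these groups vanish for $j\neq d$.
\end{definition}

We will see that $\mm$ is separated whenever $\rb(F)$ has distinct eigenvalues. The weaker condition is useful for non-split groups, where $\Phi$ may have repeated eigenvalues for every $\chi$.

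For compact varieties, ``concentrated'' means ``not pseudo-Eisenstein'' in the sense of~\cite{He}. By~\cite{YZ}, Theorem 1.5, it then holds as soon as $\mm$ is generic at one odd auxiliary prime. A concentrated $\mm$ is non-Eisenstein if the constituents of the localized $\overline\QQ_l$-cohomology are lifts of one irreducible $\rb$ of dimension $\dim V$. This is the situation of~\cite{He}.

\emph{From now on $\mm$ is non-Eisenstein and separated.}

\begin{lemma}\label{lem:regular}
The point $\chi$ is very regular.
\end{lemma}

\begin{proof}
Let $\theta=\Ad(t_0\sigma)$. Since $\mm$ is separated, any endomorphism of $V$ that commutes with $\Phi$ preserves every $V_\lambda$.

Suppose that $z_a(\chi)=1$. Then $\theta$ fixes some $y\in\hg_a$ whose root components are all nonzero. The orbit $a$ meets a simple factor that acts nontrivially on $V$, so $dr(y)\neq0$. But $dr(y)$ commutes with $\Phi$ and shifts the weights of $D$ by $a\neq0$. This is a contradiction.

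Suppose that $w\chi=\chi$. Then $w(t_0)\sigma$ is conjugate to $t_0\sigma$ under $\hat T$, so some lift of $w$ commutes with $t_0\sigma$. Therefore $w$ fixes every weight of $D$ on $V$. It follows that $w^{-1}\rho^\vee-\rho^\vee$ is orthogonal to all the weights of $\hat T$ on $V$. So $w$ is trivial in each simple factor that acts nontrivially on $V$. As $w$ is fixed by $\sigma$, we get $w=1$.

For linear independence, it suffices to show that the elements of $\Sigma$ lie in an open half-space and have pairwise nonpositive inner products. Macdonald's identity~\cite{Ma} reads
$$\sum_{w\in W}\ \prod_{a>0}\frac{p^{|a|}-z_a(w\chi)}{1-z_a(w\chi)}=[K:I].$$
The right side is nonzero in $k$, so some term on the left is nonzero. For this $w$, all the elements of $w\Sigma$ are negative. This gives the half-space.

On $\hg_a$ we have $\theta=a(t_0)\sigma$. So for each $a\in\Sigma$ there is an eigenvector $y_a$ of $\sigma$ in $\hg_a$ over $\overline\QQ_l$ whose eigenvalue $\zeta_a$ reduces to $p/a(t_0)$. Suppose that $a\neq b$ in $\Sigma$ have positive inner product. The Killing form provides an eigenvector $y'\in\hg_{-b}$, with eigenvalue $\zeta_b^{-1}$, that pairs nontrivially with $y_b$. Then $y_b$ and $y'$ generate a copy of $\mathfrak{sl}_2$ for which $y_a$ has positive weight. Hence $[y',y_a]\neq0$. This vector lies in a sum of root spaces, has weight $a-b$ for $D^0$, and has eigenvalue $\zeta_a/\zeta_b$ for $\sigma$. So over $k$ the operator $\theta$ has the eigenvalue $p/p=1$ on some $\hg_c$, which we have already excluded.
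\end{proof}

\begin{lemma}\label{lem:weight}
For each $a\in\Psi$ there is a weight $\lambda_a$ of $D$ such that $V_{\lambda_a}$ is a line, and $dr(y)V_{\lambda_a}\neq0$ for every $y\in\hg_a$ whose root components are all nonzero.
\end{lemma}

\begin{proof}
Let $\nu$ be the highest weight of $V$. The cocharacter $a^\vee=\sum_{\alpha\in a}\alpha^\vee$ is nonzero and fixed by $\sigma$. Choose $w\in W$ such that $w^{-1}a^\vee$ is antidominant. It then has strictly negative coefficients on all the simple coroots of a $\sigma$-orbit of simple factors, so $\langle w\nu,a^\vee\rangle<0$. Hence $\langle w\nu,\alpha^\vee\rangle=-1$ for some $\alpha\in a$, and the root space of $\alpha$ acts nontrivially on the line of weight $w\nu$. The other roots in $a$ send this line to other weight spaces of $\hat T$. Take $\lambda_a=w\nu|_D$. Its weight space is a line because $2\rho^\vee$ factors through $D$.
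\end{proof}

Fix such a $\lambda_a$ for each $a\in\Sigma$. On any finite-dimensional representation of the Weil group of $E_v$ over $k$, let $\epsilon_\lambda$ be the projector onto the generalized eigenspaces of $F$ for the eigenvalues of $\Phi$ on $V_\lambda$. Define the \emph{monodromy in the direction $a$} to be
$$N_a=\epsilon_{\lambda_a+a}\circ\tau\circ\epsilon_{\lambda_a}.$$
It commutes with all equivariant maps, and it vanishes on unramified representations. Put
$$J_0=\{a\in\Sigma: N_a\neq0\text{ on }\rb\}.$$
Given $\chi$, this set depends only on the restriction of $\rb$ to a decomposition group at $v$. The first of our main theorems shows in particular that it is independent of the choice of $\phi$, $\tau$ and the $\lambda_a$.

\begin{theorem}\label{thm:main1}
Let $\mm$ be non-Eisenstein and separated, and let $i$ be the least degree with $H^i(I)_\mm\neq0$.
\begin{enumerate}
\item Every simple $\CH$-submodule of $H^i(I)_\mm$ is isomorphic to the generic module $L_\Sigma$.
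\item The constituents of the $\CH$-module $H^*(I)_\mm$ are exactly the $L_J$ with $J\supset J_0$.
\item For some $m\geq1$ there is an isomorphism of $\CH$-modules
$$\Hom_{\gal(\overline E/E)}(\rb,H^i(I)[\mm])\cong\Pi_{J_0}^{\oplus m}.$$
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:main2}
Let $\mm$ be non-Eisenstein and separated, and let $P\supset I$ be a parahoric with $l\nmid[P:I]$. Then $H^*(P)_\mm\neq0$ if and only if $e_P\Pi_{J_0}\neq0$.

Suppose that $P\subset K$, and let $\Psi_M\subset\Psi$ come from the corresponding standard Levi subgroup $M$. Then the condition holds if and only if $wJ_0\subset\Psi^+\setminus\Psi_M$ for some $w\in W$. In particular, $H^*(K)_\mm\neq0$ if and only if $\rb$ is unramified at $v$.
\end{theorem}

Now suppose that $\mm$ is concentrated. Then $H^d_c((X_I)_{\overline E},\overline\ZZ_l)_\mm$ is free, with reduction $H^d(I)_\mm$. After inverting $l$ it is a summand of interior cohomology. It is therefore a direct sum of spaces of invariants in discrete automorphic representations $\pi$. We call these $\pi$ the \emph{lifts} of $\mm$.

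Let $\pi_p$ be the component of a lift at $G(\QQ_p)$. The central character of $\pi_p^I$ is represented by a unique $\tilde\chi\in S(\overline\ZZ_l)$ that reduces to $\chi$. Put $\Sigma(\pi)=\Sigma(\tilde\chi)$, a subset of $\Sigma$. For generic $\pi_p$ this is what we called the monodromy type in the introduction. Such a $\pi_p$ is unramified if $\Sigma(\pi)$ is empty, and is a twist of the Steinberg representation if $\Sigma(\pi)$ is the set of orbits of a system of simple roots.

\begin{theorem}\label{thm:main3}
Let $\mm$ be non-Eisenstein, separated and concentrated. Then $\pi_p^I$ is generic for every lift $\pi$. A subset $J$ of $\Sigma$ is equal to $\Sigma(\pi)$ for some lift $\pi$ if and only if $J\supset J_0$.
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The coherent Springer sheaf}\label{sec:springer}

We now work over $k$. A tame parameter sends $\phi$ to $g\sigma$ and $\tau$ to $u$, where $g,u\in\hat G$ satisfy $g\sigma(u)g^{-1}=u^p$. Let $\Loc$ be the open and closed substack of the stack of such pairs, modulo $\hat G$, on whose points $u$ is unipotent. Let $\Loc_{\hat B}$ be the derived stack of pairs $(g,u)\in\hat B\times\hat U$, modulo $\hat B$, with the same equation imposed in $\hat U$. The natural map $\eta:\Loc_{\hat B}\to\Loc$ is proper, and the \emph{coherent Springer sheaf} is $\CS=R\eta_*\OO$.

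The representation $V$ defines a vector bundle $\CV$ on $\Loc$. It has a tautological action of the Weil group of $E_v$, in which $F$ acts by $r((g\sigma)^f)$, the element $\tau$ acts by $r(u)$, and wild inertia acts trivially.

\begin{theorem}[Zhu, Yang--Zhu]\label{thm:YZ}
\leavevmode
\begin{enumerate}
\item There is an isomorphism $\CH^{\rm op}\cong\End(\CS)$, under which $\CZ$ acts through the natural map $\Loc\to S/W$. The summand $e_K\CS$ is supported on the locus $u=1$.
\item There is an ind-coherent sheaf $\mathfrak I$ on $\Loc$, with an action of the Hecke operators away from $p$, and there are isomorphisms
$$H^j(I)\cong\Ext^{j-d}(\CS\otimes\CV^*,\mathfrak I).$$
They are equivariant for those operators, for $\CH$, and for the Weil group of $E_v$.
\end{enumerate}
\end{theorem}

Part (1) comes from Zhu's fully faithful functor. It sends the compact inductions of the trivial representation from $I$ and from $K$ to $\CS$ and to the structure sheaf of the unramified locus, respectively. See~\cite{Zh}, \S1.2 and Corollary 1.9, and~\cite{YZ}, \S3, for the center. Part (2) is~\cite{YZ}, Theorem 1.10, whose proof uses the Igusa stacks of~\cite{DHKZ}.

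If $G'\neq1$, the cited theorem concerns the product of the stacks for $G$ and $G'$, and the Springer sheaf $\CS\boxtimes\CS'$. Our $\mathfrak I$ then represents the functor that sends $A$ to the derived Hom from $A\boxtimes e_{P'}\CS'$ to the sheaf of Yang and Zhu. We will use no further property of $\mathfrak I$.

Let $R$ be as in Section~\ref{sec:hecke}. Write $\Loc_R$ and $\hS$ for the base changes of $\Loc$ and $\CS$ along the flat map $\CZ\to R$. For $J\subset\Sigma$ put
$$\OO_J=R[x_a:a\in J]/(u_ax_a:a\in J).$$
Let $D$ act on $\spec\OO_J$ by scaling the coordinate $x_a$ by the character $a$, and let $Y=[\spec\OO_\Sigma/D]$. We view $\OO_J$ as the quotient of $\OO_\Sigma$ by the $x_a$ with $a\notin J$, and so as a sheaf on $Y$. Lift the tautological point of $S(R)$ to a point $t\in\hat T(R)$ that reduces to $t_0$.

\begin{lemma}\label{lem:local}
There are vectors $E_a\in\hg_a\otimes R$, with unit root components, such that
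$$g=t,\qquad u=\exp\Bigl(\sum_{a\in\Sigma}x_aE_a\Bigr)$$
defines a finite map $\eta:Y\to\Loc_R$. If $\CS_J=\eta_*\OO_J$, then $\hS\cong\bigoplus_{w\in W}\CS_{J(w)}$.
\end{lemma}

\begin{proof}
The map $\Loc_{\hat B}\to S/W$ factors through $S$, and $S\times_{S/W}\spec R$ is the disjoint union of the points $wt$. So the base change of $\Loc_{\hat B}$ has one piece for each $w$.

Put $U_w=w^{-1}\hat Uw$, and let $U'$ be an intersection of groups $U_w$. Let $Y(U')$ be the stack defined like $\Loc_{\hat B}$ using $\hat TU'$ and $U'$, and then pulled back along $\spec R\to S$. Conjugation by a $\sigma$-fixed lift of $w$ identifies the $w$th piece with $Y(U_w)$, over $\Loc_R$.

We compute $Y(U')$. Let $\theta=\Ad(t\sigma)$. Using the action of $\hat T$ we may write $g=nt$ with $n\in U'$. This reduces the group to $U'\rtimes D$, and $y\in U'$ acts by $n\mapsto yn\theta(y)^{-1}$. The operator $1-\theta$ is invertible on each $\hg_a\otimes R$. Filtering $U'$ by height, we see that $y\mapsto y\theta(y)^{-1}$ is an automorphism of the scheme $U'_R$. We may therefore take $n=1$, and we obtain
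$$Y(U')=[\{u\in U'_R:\theta(u)=u^p\}/D],$$
with the equation understood in the derived sense.

Since $l$ exceeds the Coxeter number, the exponential map of $U'$ in characteristic zero is an isomorphism over $\ZZ_{(l)}$ (\cite{Se}, \S2.2). Its reduction is compatible with $\hat T$, with $\sigma$, with powers, and with inclusions among the groups $U'$. The equation thus becomes the linear equation $(\theta-p)x=0$ on the Lie algebra of $U'$. This splits over the orbits $a$ that occur in $U'$.

Let $e$ be a root vector in $\hg_a$, let $m=|a|$, and put $E_a=\sum_{j=0}^{m-1}p^{m-1-j}\theta^je$. Then $(\theta-p)E_a=u_ae$. The vectors $e,\dots,\theta^{m-2}e$ span a complement to $E_a$, and $\theta-p$ maps this span isomorphically onto a complement to $e$. So the equation on $\hg_a$ is equivalent to $x=x_aE_a$ together with $u_ax_a=0$. If $a\notin\Sigma$, this just says that $x_a=0$.

The elements $u_ax_a$ for $a\in\Sigma$ form a regular sequence, because the $u_a$ do. Hence $Y(U')$ is the classical stack $[\spec\OO_J/D]$, where $J$ is the set of $a\in\Sigma$ that occur in $U'$.

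Choose $w_1$ with $J(w_1)=\Sigma$, so that $Y=Y(U_{w_1})$. The map from $Y$ to $\Loc_R$ is proper. It is also affine, since $\hat G\times^D\spec\OO_\Sigma$ is affine, so it is finite. For any $w$, the maps
$$Y(U_w)\xleftarrow{\ \sim\ }Y(U_w\cap U_{w_1})\longrightarrow Y$$
lie over $\Loc_R$. They identify the $w$th piece with the closed substack of $Y$ defined by $\OO_{J(w)}$.
\end{proof}

By flat base change, $\End(\hS)=\hH^{\rm op}$. We next match the decomposition above with the one given by the idempotents $e_w$. For $a\in\Sigma\setminus J$ we abbreviate $J\cup\{a\}$ to $Ja$.

\begin{lemma}\label{lem:match}
We have $e_w\hS\cong\CS_{J(w)}$ for every $w\in W$.
\end{lemma}

\begin{proof}
Both decompositions of $\hS$ have $|W|$ nonzero summands, and each $e_w\hS$ has local endomorphism ring. By the Krull--Schmidt theorem, they agree up to isomorphism and order. So by Lemma~\ref{lem:hecke} there is a map $\beta$ from the set of subsets of $\Sigma$ onto itself such that $\CS_J\cong e_w\hS$ exactly when $J(w)=\beta(J)$. It is necessarily bijective.

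If $J\neq\emptyset$, the support of $\CS_J$ contains a point with $u\neq1$. Theorem~\ref{thm:YZ}(1) and Lemma~\ref{lem:hecke}(3) therefore give $\beta(\emptyset)=\emptyset$.

Multiplication by $u_a$ on $\OO_J$ factors through $\OO_{Ja}$. By Lemma~\ref{lem:hecke}(1), it follows that $u_b$ divides $u_a$ for every $b$ in the nonempty set $\beta(J)\,\triangle\,\beta(Ja)$. So this set is $\{a\}$. By induction on $|J|$, the map $\beta$ is the identity.
\end{proof}

For a coherent sheaf $A$ on $Y$, put
$$C^j(A)=\Ext^{j-d}(\eta_*A,\mathfrak I_R)_\mm,$$
where $\mathfrak I_R$ is the pullback of $\mathfrak I$ to $\Loc_R$. These contravariant functors turn short exact sequences into long ones. For a character $\lambda$ of $D$, write $A(\lambda)$ for the twist of $A$ by $\lambda$. Define
$$H^j_J(\lambda)=C^j(\OO_J(-\lambda)),\qquad H^j_J=C^j(\OO_J\otimes V^*)=\bigoplus_\lambda V_\lambda\otimes H^j_J(\lambda).$$
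By Theorem~\ref{thm:YZ}, flat base change, the projection formula and Lemma~\ref{lem:match},
$$H^j_J\cong e_wH^j(I)_\mm\qquad\text{whenever } J(w)=J .$$
Fix such a $w$ for each $J$, and an isomorphism as in Lemma~\ref{lem:match}. Then $H^j_J$ is a representation of $\gal(\overline E/E)$.

The surjection $\OO_{Ja}\to\OO_J$ and the map $u_a:\OO_J\to\OO_{Ja}$ induce maps
$$\iota_a:H^j_J\to H^j_{Ja},\qquad \kappa_a:H^j_{Ja}\to H^j_J,\qquad \kappa_a\iota_a=u_a .$$
They respect the decomposition by $\lambda$, and the maps for different $a$ commute. Since they come from morphisms between summands of $\hS$, they are given by elements of $\hH$. \emph{In particular they commute with $\TT$ and with $\gal(\overline E/E)$.}

\begin{proposition}\label{prop:key}
\leavevmode
\begin{enumerate}
\item We have $\epsilon_\lambda H^j_J=V_\lambda\otimes H^j_J(\lambda)$ for every weight $\lambda$ of $V$.
\item If $a\notin J$, then $N_a=0$ on $H^j_J$. Inertia acts trivially on $H^j_\emptyset$.
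\item Let $a\notin J$ and $\lambda=\lambda_a$. In the least degree $i$ with $H^i(I)_\mm\neq0$, the sequence
\begin{equation}\label{eq:four}
0\to H^i_J(\lambda)\xrightarrow{\ \iota_a\ }H^i_{Ja}(\lambda)\xrightarrow{\ x_a\ }H^i_{Ja}(\lambda+a)\xrightarrow{\ \kappa_a\ }H^i_J(\lambda+a)\to0
\end{equation}
is exact at its first two terms, and $\iota_a$ maps $\epsilon_\lambda H^i_J$ isomorphically onto the kernel of $N_a$ on $\epsilon_\lambda H^i_{Ja}$. If $\mm$ is concentrated, the whole sequence is exact.
\end{enumerate}
\end{proposition}

\begin{proof}
On the pullback of $\CV$ to $Y$, the element $F$ acts by $r((t\sigma)^f)$. This preserves each $V_\lambda\otimes R$ and is congruent to $\Phi$ modulo $\mm_R$. The ideal $\mm_R$ acts nilpotently on $H^j_J$, and $\mm$ is separated. This proves (1).

The element $\tau$ acts by $r(\exp\sum_bx_bE_b)$. This is a polynomial in the $x_b$ with coefficients in $\End(V)\otimes R$, and its constant term is $1$. The coefficient of $\prod x_b^{m_b}$ shifts weights by $\sum m_bb$. The elements of $\Sigma$ are linearly independent, so the only term that shifts weights by $a$ is $x_a\,dr(E_a)$. With $\lambda=\lambda_a$, we conclude that
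\begin{equation}\label{eq:N}
N_a=dr(E_a)\otimes x_a:\ V_\lambda\otimes H^j_J(\lambda)\longrightarrow V_{\lambda+a}\otimes H^j_J(\lambda+a).
\end{equation}
Since $x_a=0$ in $\OO_J$ for $a\notin J$, this description of $\tau$ proves (2).

As an $R$-module, $\OO_J$ is a direct sum of quotients of $R$ by some of the $u_b$ with $b\in J$. So $u_a$ is not a zero divisor on $\OO_J$. Since $\OO_{Ja}=\OO_J[x_a]/(u_ax_a)$, there is an exact sequence
$$0\to\OO_J(-\lambda-a)\xrightarrow{\ u_a\ }\OO_{Ja}(-\lambda-a)\xrightarrow{\ x_a\ }\OO_{Ja}(-\lambda)\to\OO_J(-\lambda)\to0 .$$
Let $Z^j$ be the value of $C^j$ on the image of the middle arrow. We obtain long exact sequences
\begin{gather*}
\cdots\to Z^{j-1}\to H^j_J(\lambda)\xrightarrow{\iota_a}H^j_{Ja}(\lambda)\to Z^j\to H^{j+1}_J(\lambda)\to\cdots,\\
\cdots\to H^{j-1}_J(\lambda+a)\to Z^j\to H^j_{Ja}(\lambda+a)\xrightarrow{\kappa_a}H^j_J(\lambda+a)\to Z^{j+1}\to\cdots,
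\end{gather*}
in which the composite through $Z^j$ is $x_a$.

Both $\lambda$ and $\lambda+a$ are weights of $V$, by Lemma~\ref{lem:weight}. So each of the groups $H^j$ here is a summand of $H^j(I)_\mm$, and vanishes for $j<i$. The second sequence then shows that $Z^{i-1}=0$ and that $Z^i$ injects into $H^i_{Ja}(\lambda+a)$. The first sequence now gives exactness of~\eqref{eq:four} at its first two terms. By Lemma~\ref{lem:weight}, the map $dr(E_a)$ is a split injection on $V_\lambda\otimes R$. So the assertion about $N_a$ follows from~\eqref{eq:N}.

If $\mm$ is concentrated, the first sequence also shows that $H^i_{Ja}(\lambda)\to Z^i$ is surjective and that $Z^{i+1}=0$. This gives exactness at the last two terms.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorems}\label{sec:proof}

The global Galois action enters through the following observation.
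\begin{itemize}
\item[$(*)$] If $Q$ is a Galois subquotient of $H^*(I)_\mm$, and $\epsilon_\lambda Q=0$ for one weight $\lambda$ of $V$, then $Q=0$.
\end{itemize}
Indeed, a nonzero $Q$ has $\rb$ as a constituent, and $\epsilon_\lambda\rb\neq0$.

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Let $a\notin J$. The kernel of $\iota_a:H^i_J\to H^i_{Ja}$ is stable under Galois. It is killed by $\epsilon_{\lambda_a}$, by Proposition~\ref{prop:key}(3). So $\iota_a$ is injective by $(*)$.

On the other hand, $\iota_a$ is given by an element of $e_{w'}\hH e_w$ with $J(w)=J$ and $J(w')=Ja$. Such an element kills $L_J$, whereas $e_wL_J\ne0$. So $L_J$ does not embed in $H^i(I)_\mm$ unless $J=\Sigma$. This proves (1).

Suppose that $J\not\supset J_0$, and choose $a\in J_0\setminus J$. Then $N_a$ vanishes on $H^j_J$ for every $j$, but it does not vanish on $\rb$. Hence
\begin{equation}\label{eq:vanish}
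H^*_J=0\qquad\text{if }J\not\supset J_0 .
\end{equation}

Now put
$$\mathcal M=\Hom_{\gal(\overline E/E)}(\rb,H^i(I)[\mm]),\qquad \mathcal M_J=\Hom_{\gal(\overline E/E)}(\rb,H^i_J[\mm]).$$
The module $\mathcal M$ is nonzero, since $H^i(I)[\mm]$ is nonzero and all its constituents are $\rb$. We claim that $\iota_a:\mathcal M_J\to\mathcal M_{Ja}$ is bijective when $a\notin J\cup J_0$.

It is injective by the first paragraph. Let $h:\rb\to H^i_{Ja}[\mm]$ be equivariant. Since $N_a=0$ on $\rb$, the subspace $h(\epsilon_{\lambda_a}\rb)$ is killed by $N_a$. By Proposition~\ref{prop:key}(3), it lies in $\iota_a(H^i_J)$. So $h^{-1}(\iota_aH^i_J)$ is a nonzero subrepresentation of $\rb$, and is therefore all of $\rb$. As $\iota_a$ is injective and $\TT$-linear, $h$ factors through $H^i_J[\mm]$. This proves the claim.

It follows that $\mathcal M_J=0$ for $J\not\supset J_0$, and that a composite of maps $\iota_a$ carries $\mathcal M_{J_0}$ bijectively onto $\mathcal M_J$ for $J\supset J_0$. In particular $m=\dim\mathcal M_{J_0}$ is positive. Together with~\eqref{eq:vanish}, this proves (2).

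Choose $w$ with $J(w)=J_0$. Since $\mm_R$ kills $\mathcal M$, the action of $\hH$ gives a map of $\CH$-modules
$$(\hH e_w/\mm_R\hH e_w)\otimes_ke_w\mathcal M\longrightarrow\mathcal M .$$
We have just seen that $e_w\mathcal M$ generates $\mathcal M$, so this map is surjective. The part of the source cut out by $e_{w'}$ has dimension $m$. The corresponding part of the target has dimension $m$ if $J(w')\supset J_0$, and is zero otherwise. So the map induces an isomorphism $\Pi_{J_0}\otimes e_w\mathcal M\cong\mathcal M$, which is (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
The modules $H^*(I)_\mm$ and $\Pi_{J_0}$ have the same set of constituents. So the idempotent $e_P$ kills one if and only if it kills the other.

Let $P\subset K$. The subalgebra of $\CH$ generated by $\CA$ and the $T_s$ for $s\in W_M$ is the Iwahori--Hecke algebra of $M$, and $e_P$ is its spherical idempotent. Every $w\chi$ is very regular for $M$. Apply Lemma~\ref{lem:hecke} to the constituents of $\Pi_{J_0}$ over this subalgebra. We find that $e_P\Pi_{J_0}\neq0$ if and only if some $w$ satisfies
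$$wJ_0\subset\Psi^+\qquad\text{and}\qquad w\Sigma\cap\Psi_M\cap\Psi^+=\emptyset .$$
These conditions imply that $wJ_0\subset\Psi^+\setminus\Psi_M$. Conversely, suppose that $w$ has this last property. By linear independence, some element of $W_M$ makes all of $w\Sigma\cap\Psi_M$ negative. Since $W_M$ preserves $\Psi^+\setminus\Psi_M$, multiplying $w$ by this element achieves both conditions.

For $P=K$ the criterion says that $J_0=\emptyset$. This holds if $\rb$ is unramified at $v$. Conversely, if $J_0=\emptyset$, then $\rb$ occurs in $H^i_\emptyset$, which is unramified by Proposition~\ref{prop:key}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
All cohomology is now in degree $d$, and we drop the superscript.

Let $\pi$ be a lift. The point $\tilde\chi$ is very regular, because $\chi$ is. By Lemma~\ref{lem:hecke} over $\overline\QQ_l$, there is a subset $J'$ of $\Sigma(\pi)$ such that the characters of $\CA$ on $\pi_p^I$ are the $w\tilde\chi$ with $J(w)\cap\Sigma(\pi)=J'$. Each of them occurs once. Intersect a copy of $\pi_p^I$ with the integral cohomology and reduce. The result is a nonzero submodule of $H^d(I)_\mm$, so it contains $L_\Sigma$ by Theorem~\ref{thm:main1}(1). Hence $J'=\Sigma(\pi)$, and $\pi_p^I$ is generic.

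Decompose the localized $\overline\QQ_l$-cohomology into simple $\CH$-modules, and let $n_J$ be the number of summands with $\Sigma(\pi)=J$. By the previous paragraph, a summand contributes one dimension to $H_J$ if $\Sigma(\pi)\subset J$, and none otherwise. So $\dim H_J=\sum_{J'\subset J}n_{J'}$, or equivalently
\begin{equation}\label{eq:mobius}
n_J=\sum_{J'\subset J}(-1)^{|J\setminus J'|}\dim H_{J'} .
\end{equation}
By~\eqref{eq:vanish}, $n_J=0$ unless $J\supset J_0$. To prove that the other $n_J$ are positive, we realize them as dimensions of ``new quotients''.

For $\Theta\subset J$, put
$$Q^\Theta_J=H_J\Big/\sum_{b\in\Theta}\iota_bH_{J\setminus\{b\}} .$$
This is a Galois module. It inherits the decomposition into the spaces $V_\lambda\otimes Q^\Theta_J(\lambda)$, as well as the maps $\iota_a$, $x_a$ and $\kappa_a$ for $a\notin\Theta$. We claim that for all $J\supset\Theta$ and $a\notin J$:
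\begin{enumerate}
\item[(a)] the sequence~\eqref{eq:four} is exact with $Q^\Theta$ in place of $H$, and
\item[(b)] $\iota_a:Q^\Theta_J\to Q^\Theta_{Ja}$ is injective, and $\kappa_a:Q^\Theta_{Ja}\to Q^\Theta_J$ is surjective.
\end{enumerate}
Statement (a) implies (b) by $(*)$, since it shows that $\epsilon_{\lambda_a}$ kills the kernel of $\iota_a$ and that $\epsilon_{\lambda_a+a}$ kills the cokernel of $\kappa_a$.

We prove (a) by induction on $|\Theta|$. For $\Theta=\emptyset$ it is Proposition~\ref{prop:key}(3). Assume it for $\Theta$, and let $b\in J\setminus\Theta$. By (b), the map $\iota_b$ embeds the exact sequence for $(\Theta,J\setminus\{b\},a)$ in the exact sequence for $(\Theta,J,a)$. The quotient is the sequence for $(\Theta\cup\{b\},J,a)$, which is therefore exact. This proves the claim.

By the injectivity in (b), we have
$$\dim Q^{\Theta\cup\{b\}}_J=\dim Q^\Theta_J-\dim Q^\Theta_{J\setminus\{b\}} .$$
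Comparing with~\eqref{eq:mobius} gives $n_J=\dim Q^J_J$. By~\eqref{eq:vanish} and Theorem~\ref{thm:main1}(2), we have $Q^{J_0}_{J_0}=H_{J_0}\neq0$. Finally, for $a\notin J$ the map $\kappa_a$ induces a surjection
$$Q^{Ja}_{Ja}=Q^J_{Ja}/\iota_aQ^J_J\longrightarrow Q^J_J/u_aQ^J_J .$$
Since $u_a$ acts nilpotently, $Q^J_J\ne0$ implies $Q^{Ja}_{Ja}\neq0$. Hence $n_J>0$ for every $J\supset J_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
It remains only to check that a non-Eisenstein $\mm$ is separated if $\rb(F)$ has distinct eigenvalues. The characteristic polynomial of $F$ on $\CV$ has coefficients in $\CZ$. By the Cayley--Hamilton theorem and Theorem~\ref{thm:YZ}, the operator $F$ on $H^*(I)$ satisfies this polynomial. So every eigenvalue of $\rb(F)$ is an eigenvalue of $\Phi$. There are $\dim V$ of them, so they are all the eigenvalues of $\Phi$, and each is simple.
\end{proof}

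\begin{remark}
Suppose that the hypotheses hold at each of finitely many primes, and that the level is Iwahori at all of them. The sequence~\eqref{eq:four} at one prime is equivariant for the Hecke algebras at the others. So the proofs of this section apply with $\Sigma$ and $J_0$ replaced by their disjoint unions over these primes. The monodromy types of a lift can therefore be prescribed at all of them at once, as in~\cite{DT}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix: Large image implies non-Eisenstein}

Suppose that a representation $\rb:\gal(\overline E/E)\to\GL(V)$ is attached to $\mm$, in the sense that its characteristic polynomials of Frobenius are the Hecke polynomials modulo $\mm$ at almost all places. The Eichler--Shimura congruence relation (see~\cite{DHKZ}), combined with the \v Cebotarev density theorem, takes the following form.
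\begin{itemize}
\item[(ES)] For every $g\in\gal(\overline E/E)$, each eigenvalue of $g$ on $H^*(I)_\mm$ is an eigenvalue of $\rb(g)$.
\end{itemize}
We show that this determines the constituents when the image is large. Arguments of this kind appear in~\cite{MT}, in the appendix to~\cite{He}, and in~\cite{EG}. Let $n=\dim V$, and let $\hat G^{\rm sc}$ be the simply connected cover of the derived group of $\hat G$, split over $\FF_l$.

\begin{proposition}
Suppose that {\rm(ES)} holds and that $l-1>2n\cdot n!$. Suppose also that the image $\Gamma$ of $\rb$ contains $\Gamma_0=r(\hat G^{\rm sc}(\FF_l))$ as a normal subgroup. Then $\mm$ is non-Eisenstein.
\end{proposition}

\begin{proof}
Let $Q$ be an irreducible constituent of $H^*(I)_\mm$. By (ES), the kernel of $\rb$ acts on $Q$ through a normal $l$-subgroup, and hence trivially. So $Q$ is a representation of $\Gamma$, and it is semisimple over $\Gamma_0$. By Steinberg's theorem, each simple summand over $\Gamma_0$ comes from a simple algebraic representation $L(\nu)$ of $\hat G^{\rm sc}$, with $0\leq\langle\nu,\alpha^\vee\rangle<l$ for all simple roots $\alpha$.

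Let $T$ be the split maximal torus of $\hat G^{\rm sc}$, and let $\nu'$ be a weight of $L(\nu)$. By (ES), the group $T(\FF_l)$ is covered by the kernels of the $n$ characters $\nu'-\lambda$, where $\lambda$ runs over the weights of $T$ on $V$. One of these kernels has index at most $n$. For that $\lambda$ we have
$$n!\,(\nu'-\lambda)\in(l-1)X^*(T).$$

Suppose that $\langle\nu,\alpha^\vee\rangle\geq n$ for some simple root $\alpha$. Then $\nu-j\alpha$ is a weight of $L(\nu)$ for $0\leq j\leq n$, and two of these weights share the same $\lambda$. Pairing their difference with $\alpha^\vee$, we find that $l-1$ divides $2j\cdot n!$ for some $1\leq j\leq n$. This is impossible.

So for $\nu'=\nu$ we have $|\langle\nu-\lambda,\alpha^\vee\rangle|\leq n$ for all simple $\alpha$, and the congruence forces $\nu=\lambda$. The only dominant weight of $V$ is its highest weight, so $L(\nu)=V$. In particular $\rb$ is irreducible on $\Gamma_0$, and $Q\cong\rb\otimes\psi$ for an irreducible representation $\psi$ of $\Gamma/\Gamma_0$.

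It remains to show that $\psi$ is trivial. The group $N=r(\hat U(\FF_l))$ is a Sylow $l$-subgroup of $\Gamma_0$. So every coset of $\Gamma_0$ in $\Gamma$ contains an element $g$ that normalizes $N$. Such a $g$ preserves the filtration of $V$ by the powers of the augmentation ideal of $k[N]$. Since $V$ is minuscule, the $j$th step of this filtration is spanned by the weight vectors of height at least $j$ above the lowest weight. For $x\in\FF_l^\times$, the element $h_x=r(2\rho^\vee(x))$ of $\Gamma_0$ acts on the $j$th graded piece by $x^{2j-d}$.

The eigenvalues of $gh_x$ on $V$ are therefore $c_1x^{2j_1-d},\dots,c_nx^{2j_n-d}$, with the $c_e$ independent of $x$. Here $j_1=0$, and $0<j_e<n$ for $e>1$. Let $\zeta$ be an eigenvalue of $\psi(g)=\psi(gh_x)$. By (ES), for each $x$ there is an $e$ with $\zeta c_1=c_ex^{2j_e}$. Fewer than $2n^2$ values of $x$ satisfy such an equation with $e>1$, and $2n^2<l-1$. So $\zeta=1$. Thus $\psi$ is irreducible with unipotent image, and it is trivial.
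\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
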